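\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{claim}[theorem]{\sc Claim}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}

\newcommand{\gl}{\lambda}
\newcommand{\gb}{\beta}
\newcommand{\go}{\omega}
\newcommand{\vare}{\varepsilon}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Bd}{\mathcal{B}}
\newcommand{\Kp}{\mathcal{K}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\proof}{\noindent{\sc Proof}\ }
\newcommand{\defn}{\medskip\noindent{\sc Definition}.\ }
\newcommand{\fin}{\hspace{0.2in}\vrule width 6pt height 6pt depth 0pt
\vspace{0.1in}}

\title{Large Banach Spaces with Very Few Operators --- A Construction in ZFC}
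\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Preliminaries}

Every Banach space carries the operators of the form scalar plus
compact. Lindenstrauss asked whether an infinite dimensional space must
carry any others. A space which does not is said to have {\em very few
operators}. Such spaces exist, but to our knowledge all the examples
found so far are separable. It is natural to ask whether a nonseparable
space can have very few operators, or whether enough size forces a
further operator to appear. In this paper we show in ZFC that there are
spaces with very few operators of density continuum and of arbitrarily
large densities.

The two closest earlier results are the following. The first is due to
Argyros and Haydon \cite{AH}, and the second to Koszmider, Shelah and
\'Swi\k{e}tek \cite{KSS}.

\begin{theorem}
There is a Banach space with very few operators whose dual is isomorphic
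to $\ell_1$.
\end{theorem}

\begin{theorem}
\label{kss}
Assume GCH. There are Banach spaces $C(\Omega)$ of arbitrarily large
density, with $\Omega$ compact and connected, on which every operator is
the sum of a multiplication and a weakly compact operator.
\end{theorem}

Other nonseparable spaces with few operators were known earlier. Shelah
\cite{Sh78} used $\diamondsuit$ to build a space of density $\aleph_1$ on
which every operator is a scalar plus an operator with separable range.
Shelah and Stepr\=ans \cite{SS} did this in ZFC, and Wark \cite{Wa} made
the space reflexive. There are also nonseparable hereditarily
indecomposable spaces, but their density cannot exceed the continuum
\cite{AT}. None of these results makes the error term compact. The spaces
of Theorem~\ref{kss}, for instance, contain $c_0$ and therefore have
noncompact operators with separable range.

Recall that a Banach space is a {\em Schur space} if its weakly null
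sequences are norm null. We write $\Bd(X)$ and $\Kp(X)$ for the bounded
and the compact operators on $X$. Scalars may be real or complex. Our
main result is the following.

\begin{theorem}
\label{main}
Let $\gl$ be an infinite cardinal with $\gl^{\aleph_0}=\gl$. Every Schur
space of density at most $\gl$ embeds isometrically in a Schur space $X$
of density $\gl$ such that every operator on $X$ is a scalar multiple of
the identity plus a compact operator.
\end{theorem}

The hypothesis holds for $\cont=2^{\aleph_0}$, and for $2^\kappa$
whenever $\kappa$ is infinite. We will in fact replace the scalars by any
unital Banach algebra $A$ whose underlying space is isomorphic to some
$\ell_1(I)$, and obtain $\Bd(X)=A\oplus\Kp(X)$. So every finite
dimensional unital algebra, and the convolution algebra of every monoid,
is a Calkin algebra $\Bd(X)/\Kp(X)$. Earlier realizations, by separable
spaces, include $\ell_1(\mathbb{N}_0)$ \cite{Ta}, the finite dimensional
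semisimple complex algebras \cite{KL}, and $C(\Omega)$ for compact metric
$\Omega$ \cite{Mo}.

The method comes from model theory. Mekler and Shelah \cite{MS} build
models in which every isomorphism between definable ordered fields is
definable. They predict an unwanted map with the Black Box, a substitute
for $\diamondsuit$ which is provable in ZFC, and they add an element for
which the map has no image. A smallness property of the whole
construction (types do not split over small sets) keeps an image from
appearing later. This gives definability in a weak local sense, and a
separate argument makes it global. We follow the same plan. The object
we add is a separable space, and the smallness property is the Schur
property.

Two further debts should be recorded. The Black Box is due to Shelah
\cite{Sh84}. We use it as it is used in the realization of endomorphism
rings, where one chooses between two extensions along a branch by looking
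at their difference; see Corner and G\"obel \cite{CG}. The idea of
preserving the Schur property by gluing spaces along operators of small
norm is taken from Bourgain and Pisier \cite{BP}. We do not use
\cite{AH} or the theory of hereditarily indecomposable spaces.

Section~2 describes a family of quotient spaces and proves that they are
Schur spaces. Section~3 contains the step which kills one operator,
Lemma~\ref{step}. Theorem~\ref{local} constructs a space on which all
operators are trivial in a local sense. Theorem~\ref{global} passes from
the local statement to the global one.

\subsection{Outline of Proof}

We need two classical facts.

\begin{trivlist}
\item[(F1)] Every operator from a space $C(\Omega)$, $\Omega$ compact, to
a Schur space is compact. Indeed an operator from $C(\Omega)$ to a space
not containing $c_0$ is weakly compact \cite{Pe}, and weakly compact sets
in a Schur space are compact.
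\item[(F2)] (Rosenthal's lemma \cite{Ro}.) Suppose $\mu_{nm}\geq0$,
$\sup_n\sum_m\mu_{nm}<\infty$ and $\delta>0$. Then there is an infinite
$M\subseteq\go$ with $\sum_{m\in M\setminus\{n\}}\mu_{nm}<\delta$ for all
$n\in M$.
\end{trivlist}

The space $C$ of continuous functions on the Cantor set contains a
sequence $(r_n)$ equivalent to the basis of $\ell_1$. Given a bounded
sequence $(y_n)$ in $X$, one could glue $C$ to $X$ by identifying $r_n$
with a small multiple of $y_n$. By (F1), every operator from the new
space to a Schur space would send $(y_n)$ to a relatively compact set.
The difficulty is that the new space is no longer a Schur space.

So we glue on a different space $G$, which has a subspace $K$ with
$G/K=C$. We identify $K$ with a space which lies along a branch of a
tree. This preserves the Schur property as long as no branch is used
twice. There are two ways to complete the gluing: the vectors $r_n$ can
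be sent to $0$, or to a multiple of $y_n$. Suppose an operator $T$ could
survive both. The difference of the two resulting maps on $G$ vanishes on
$K$, so it is an operator on $C$. Then (F1) shows that $(Ty_n)$ is
relatively compact modulo the span of the $y_n$. To choose the gluing
which $T$ does not survive, it is enough to know $T$ along the branch.

This knowledge is supplied by an elementary form of the Black Box. Let
$\Tr=(\gl\times2)^{<\go}$, ordered by extension. We write a node of
length $n$ as a pair in $\gl^n\times2^n$. A {\em branch} is an element of
$(\gl\times2)^\go$. A {\em trap} is a sequence $b\in\gl^\go$, and we put
$$\Tr_b=\{(b\rest n,s): n<\go,\ s\in2^n\}.$$
Each $\Tr_b$ has $\cont$ branches. Each branch of $\Tr$ lies in $\Tr_b$
for exactly one $b$, which we call its {\em owner}.

\begin{lemma}
\label{bb}
Let $D$ be a nonempty set of cardinality at most $\gl$. There are
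functions $g_b:\Tr_b\to D$, for $b\in\gl^\go$, such that for every
$g:\Tr\to D$ there is $b$ with $g_b=g\rest\Tr_b$.
\end{lemma}

\proof For each $n$ list the functions from $2^n$ to $D$ as
$(h^n_\xi:\xi<\gl)$, and put $g_b(b\rest n,s)=h^n_{b(n)}(s)$. Given $g$,
choose $b(n)$ by recursion so that $h^n_{b(n)}(s)=g(b\rest n,s)$ for all
$s\in2^n$. \fin

\section{Schur quotients}

For the rest of the paper fix an infinite cardinal $\gl=\gl^{\aleph_0}$
and a Schur space $V$ of density at most $\gl$. Fix also a unital Banach
algebra $A$ which is isomorphic as a Banach space to $\ell_1(I)$, where
$1\leq|I|\leq\gl$. We give $A$ the norm of $\ell_1(I)$, so multiplication
is bounded but perhaps not contractive. Put $\vare=1/1000$.

For a Banach space $B$ the projective tensor product $A\pt B$ is
$\ell_1(I;B)$, and it is a left $A$-module. In particular this operation
preserves isometric inclusions. A reader interested only in
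Theorem~\ref{main} can take $A$ to be the scalars and ignore the tensor
products.

Let $C=C(\{-1,1\}^\go)$. Let $r_n\in C$ be the $n$th coordinate function,
and let $R$ be the closed span of the $r_n$. We have
\begin{equation}
\label{rad}
\sum|c_n|\leq2\Big\|\sum c_nr_n\Big\|.
\end{equation}
Put $Z=C/R$ and write $\bar f$ for the image in $Z$ of $f\in C$. Fix
finite dimensional subspaces $0=Z_0\subseteq Z_1\subseteq\cdots$ of $Z$
with dense union.

Our set $J$ of {\em coordinates} is a disjoint union of four parts. Each
coordinate $j$ carries a Banach space $C_j$.
\begin{trivlist}
\item[(i)] The {\em nodes} $t\in\Tr$. If $t$ has length $n$ then
$C_t=Z_{n+1}$.
\item[(ii)] The {\em ends} $\gb=(\eta,\xi)$, where $\eta$ is a branch and
$\xi<\gl$. Here $C_\gb=C$. We call $\eta$ the branch of $\gb$, and we say
that $\gb$ lies above each node $\eta\rest n$.
\item[(iii)] A set $\Lambda$ of $\gl$ {\em free} coordinates, each
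carrying the scalar field.
\item[(iv)] One coordinate $*$, with $C_*=V$.
\end{trivlist}
Let $W^0$ be the closed subspace of $(\bigoplus_{j\in J}C_j)_{\ell_1}$
consisting of those $w$ which satisfy
\begin{equation}
\label{flow}
\sum_{s\in\Tr,\ s\supseteq t}w_s+\sum_{\gb\ {\rm above}\ t}\bar w_\gb\in Z_n
\qquad\mbox{for every $n$ and every node $t$ of length $n$.}
\end{equation}
Let $N^0$ consist of those $w$ which vanish off the ends and have
$w_\gb\in R$ for every end $\gb$. Clearly $N^0\subseteq W^0$. Put
$$W=A\pt W^0,\qquad N=A\pt N^0.$$

An element of $W$ has a component in $A\pt C_j$ for each $j\in J$, and its
norm is the sum of the norms of these components. Its {\em support} is
the countable set of $j$ at which the component is nonzero. For
$S\subseteq J$ let $W_S$ and $N_S$ be the submodules of elements supported
in $S$. For $i\in\Lambda$ let $e_i\in W$ be the element with component $1$
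at $i$ and $0$ elsewhere. Thus $\|ae_i\|=\|a\|$ for $a\in A$. Since
$\gl^{\aleph_0}=\gl$, the space $W$ has cardinality $\gl$.

\defn A {\em frame} is a triple $(S,L,Y)$, where $S\subseteq J$,
$L\subseteq S\cap\Lambda$, and $Y:N_S+W_L\to W_S$ is an operator of norm
at most $\vare$. Its space is
$$X(S,L,Y)=W_S/(1-Y)(N_S+W_L).$$
(The subspace is closed because $1-Y$ is bounded below.) A frame
$(S',L',Y')$ {\em extends} $(S,L,Y)$ if $S\subseteq S'$, $L=L'\cap S$ and
$Y'$ extends $Y$.

\begin{proposition}
\label{isom}
If $(S',L',Y')$ extends $(S,L,Y)$, then the natural map from $X(S,L,Y)$
to $X(S',L',Y')$ is isometric.
\end{proposition}

\proof The map is a contraction. Let $w\in W_S$. Write an element of
$N_{S'}+W_{L'}$ as $v+v'$, where $v\in N_S+W_L$ and $v'$ is supported
outside $S$. Since $w+(1-Y)v$ is supported in $S$,
$$\|w+(1-Y')(v+v')\|\geq\|w+(1-Y)v\|+\|v'\|-\|Y'v'\|\geq\|w+(1-Y)v\|.$$
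So the map does not decrease norms. \fin

\defn A set $S\subseteq J$ is {\em simple} if distinct ends in $S$ have
distinct branches.

\begin{proposition}
\label{schur}
If $(S,L,Y)$ is a frame and $S$ is simple, then $X=X(S,L,Y)$ is a Schur
space.
\end{proposition}

\proof We first dispose of the coordinate $*$. Suppose $*\in S$. By
Proposition~\ref{isom} the space $W_{\{*\}}=\ell_1(I;V)$ is a closed
subspace of $X$, and it is a Schur space since it is an $\ell_1$-sum of
Schur spaces. The quotient is the space of a frame on $S\setminus\{*\}$,
obtained by deleting the component at $*$ from the values of $Y$. Suppose
this quotient is a Schur space. Then a weakly null sequence in $X$
differs by a norm null sequence from a weakly null sequence in
$W_{\{*\}}$, and so is norm null. Hence we may assume that $*\notin S$.

Put $N'=N_S+W_L$. For $w\in W_S$ let $|w|=\dist(w,N')$, and let $\|w\|_X$
be the norm of the class of $w$ in $X$. In computing either distance it is
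enough to use those $v\in N'$ with $\|v\|\leq3\|w\|$. Therefore
\begin{equation}
\label{gap}
\big|\,\|w\|_X-|w|\,\big|\leq3\vare\|w\|.
\end{equation}

The quotient $W_S/N'$ is a subspace of an $\ell_1$-sum indexed by
$I\times(S\setminus L)$. The summand at $(p,j)$ is $Z$ if $j$ is an end,
and is finite dimensional otherwise. For a set $F$ of these indices, let
$|w|_F$ be the sum of the norms of the components of $w+N'$ in $F$. Write
$F^c$ for the complement of $F$.

\begin{claim}
\label{tight}
For every finite $F$ there is a finite dimensional subspace $E$ of this
$\ell_1$-sum such that $\dist(w+N',E)\leq2|w|_{F^c}$ for all $w\in W_S$.
\end{claim}

\proof (of the claim) Choose $k$ greater than the lengths of the nodes
occurring in $F$. Since $S$ is simple, we can also arrange that distinct
ends occurring in $F$ lie above distinct nodes of length $k$. Let $E$
consist of the vectors supported in $F$ whose components at ends belong
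to $Z_k$.

Suppose $(p,\gb)\in F$ and $\gb$ is an end. Let $t$ be the node of length
$k$ below $\gb$. Let $H_{p,\gb}$ be the set of indices $(p,j)$ such that
$j$ is a node extending $t$, or an end above $t$ other than $\gb$. The
sets $H_{p,\gb}$ are pairwise disjoint and do not meet $F$. Apply
(\ref{flow}) at $t$ in the $p$th copy of $W^0$. It shows that the
component of $w+N'$ at $(p,\gb)$ is within $|w|_{H_{p,\gb}}$ of $Z_k$. So
we can move $w+N'$ into $E$ by deleting the components outside $F$ and
correcting the components at the ends in $F$. Each of these two
operations costs at most $|w|_{F^c}$. This proves the claim.

\medskip

Suppose now that $(x_n)$ is a normalized weakly null sequence in $X$.
Passing to a subsequence, we may assume that $\|x_n-x_m\|\geq1/2$ for
$n\neq m$. Choose representatives $w_n\in W_S$ with $\|w_n\|\leq2$. By
(\ref{gap}), $|w_n-w_m|\geq1/2-12\vare>1/4$ for $n\neq m$.

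For every finite $F$ there are infinitely many $n$ with
$|w_n|_{F^c}>1/20$. Otherwise Claim~\ref{tight} would put almost all the
$w_n+N'$ within $1/10$ of a compact set, and two of them would be at
distance less than $1/4$. So, after passing to a subsequence, there are
pairwise disjoint finite sets $F_n$ with $|w_n|_{F_n}>1/20$. By (F2) we
may also assume that $\sum_{m\neq n}|w_n|_{F_m}<1/40$ for all $n$. For
every finite sequence of scalars we then have
$$\Big|\sum_n c_nw_n\Big|\geq\sum_m\Big|\sum_nc_nw_n\Big|_{F_m}
\geq\frac1{40}\sum_n|c_n|.$$
By (\ref{gap}), $\|\sum c_nx_n\|\geq(1/40-6\vare)\sum|c_n|$. Thus the
convex hull of the $x_n$ stays away from $0$, which is impossible for a
weakly null sequence. \fin

\section{Building New Spaces}

It is convenient to place all the gluings we might use in one large
space. A bounded module map from $A\pt R$ to $W$ is determined by the
images of the vectors $1\otimes r_n$. So we can list the module maps of
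norm at most $\vare$ as $(Y^\xi:\xi<\gl)$, with $Y^0=0$. From now on
$Y:N\to W$ denotes the module map which is $Y^\xi$ on the summand
$A\pt R$ at each end $(\eta,\xi)$. Its norm is at most $\vare$.

\defn A set $S\subseteq J$ is {\em closed} if $Y(N_S)\subseteq W_S$. In
that case we put $X_S=W_S/(1-Y)N_S$. The set $S$ is {\em admissible} if it
is closed, simple, and contains all the coordinates which are not ends.

\medskip

Unions of closed sets are closed, and the union of a chain of admissible
sets is admissible. The range of each $Y^\xi$ is supported in a countable
set. Hence every countable subset of a closed set $S$ is contained in a
countable closed subset of $S$.

Each $X_S$ is an $A$-module. By Proposition~\ref{isom} we may regard it as
a closed subspace of $X_J$. If $S$ is admissible then $X_S$ is a Schur
space, by Proposition~\ref{schur}. We will use the same letter for an
element of $W_S$ and for its class in $X_S$.

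Next we describe what is added to the space when an end is added. Let
\begin{align*}
G&=\Big\{(z,f)\in\Big(\bigoplus_{n<\go}Z_{n+1}\Big)_{\ell_1}\oplus_1C:
\sum_nz_n+\bar f=0\Big\},\\
K&=\{(z,f)\in G:f=0\}.
\end{align*}
We identify $r\in R$ with $(0,r)\in G$. Every element of $Z$ is the sum of
an absolutely convergent series with $n$th term in $Z_{n+1}$. So
$(z,f)\mapsto f$ maps $G$ onto $C$, with kernel $K$. By the open mapping
theorem, an operator on $G$ which vanishes on $K$ factors through $C$.

Let $K_n$ be the set of $(z,0)\in K$ with $z_k=0$ for all $k>n$. The union
of the $K_n$ is dense in $K$. To see this, let $(z,0)\in K$. The sum
$\sum_{k>n}z_k=-\sum_{k\leq n}z_k$ lies in $Z_{n+1}$ and tends to $0$. We
can add it to $z_n$ and delete the later terms.

Let $\gb$ be an end with branch $\eta$, and let $(z,f)\in G$. Put $z_n$ at
the node $\eta\rest n$ for each $n$, and put $f$ at $\gb$. The resulting
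vector $w$ satisfies (\ref{flow}), since the sum at $\eta\rest n$ is
$-\sum_{k<n}z_k\in Z_n$ and the sums at other nodes are $0$. Define
$\iota_\gb:G\to W$ by $\iota_\gb(z,f)=1\otimes w$. The restriction of
$\iota_\gb$ to $K$ depends only on $\eta$, and we denote it by $m_\eta$.
Its restriction to $K_n$ depends only on $t=\eta\rest n$, and we denote it
by $m_t$.

\defn A {\em test sequence} is a sequence $y=(y_n)$ in $W$, given together
with a presentation $y_n=e_{i_n}-u_n$. Here the $i_n$ are distinct free
coordinates, and $\|au_n\|\leq\vare\|a\|$ for all $a\in A$ and all $n$. We
put $L=\{i_n:n<\go\}$, and define $Y_y:W_L\to W$ by
$Y_y(\sum a_ne_{i_n})=\sum a_nu_n$. Let
$$[y]=(1-Y_y)W_L=\Big\{\sum a_ny_n:a_n\in A,\ \sum\|a_n\|<\infty\Big\}.$$

Suppose $S$ is admissible and $y$ is a test sequence in $W_S$. The point of
the definition is that $\|Y_y\|\leq\vare$, so that the quotient
\begin{equation}
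\label{quot}
X_S/[y]=X\big(S,L,(Y\rest N_S)\oplus Y_y\big)
\end{equation}
is again the space of a frame.

Put $\theta=\vare/4$. By (\ref{rad}) and the inequality
$\|ay_n\|\leq2\|a\|$, the rule $a\otimes r_n\mapsto\theta ay_n$ defines a
module map of norm at most $\vare$. Choose $\xi(y)$ so that this map is
$Y^{\xi(y)}$. Over each branch $\eta$ we now have the two ends
$$\gb_0=(\eta,0),\qquad\gb_1=(\eta,\xi(y)).$$
In $X_J$ they satisfy $\iota_{\gb_0}(r_n)=0$ and
$\iota_{\gb_1}(r_n)=\theta y_n$.

\begin{lemma}
\label{step}
Let $y$, $\eta$, $\gb_0$ and $\gb_1$ be as above. Suppose $S$ and $S'$ are
admissible, $T$ is an operator on $X_S$, and the following hold.
\begin{trivlist}
\item[(i)] $\gb_1\in S$, $\gb_0\in S'$, and $y$ lies in
$W_{S\setminus\{\gb_1\}}$.
\item[(ii)] The only two distinct ends in $S\cup S'$ with the same branch
are $\gb_0$ and $\gb_1$.
\item[(iii)] There is an operator $U:G\to X_{S'}$ which vanishes on $R$
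and equals $Tm_\eta$ on $K$.
\end{trivlist}
Then $\{Ty_n:n<\go\}$ is relatively compact in $X_S/[y]$.
\end{lemma}

\proof We merge the two ends. Let
$S^-=(S\cup S')\setminus\{\gb_1\}$, which is simple by (ii). Let
$P:W_{S\cup S'}\to W_{S^-}$ remove the component at $\gb_1$ and add it to
the component at $\gb_0$. This preserves (\ref{flow}), because the two
ends lie above the same nodes. Also $\|P\|\leq1$, and $P$ fixes $[y]$
pointwise.

Let $Y^-$ be $PY$ on $N_{S^-}$ and $Y_y$ on $W_L$. Then $(S^-,L,Y^-)$ is a
frame. Its space $Q$ is a Schur space by Proposition~\ref{schur}. Since
$Y$ vanishes on $N_{\{\gb_0\}}$ and maps $N_{\{\gb_1\}}$ into $[y]$, we
have
\begin{equation}
\label{merge}
\begin{array}{ll}
P(1-Y)v=(1-Y^-)v&\mbox{for }v\in N_{S^-},\\[3pt]
P(1-Y)v\in(1-Y^-)Pv+[y]&\mbox{for }v\in N_{\{\gb_1\}}.
\end{array}
\end{equation}
As $[y]=(1-Y^-)W_L$, it follows that $P$ induces an operator
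$\tilde P:X_{S\cup S'}\to Q$ which annihilates $[y]$.

We check that $\tilde P$ embeds $X_S/[y]$ isometrically in $Q$. Put
$S^\circ=(S\setminus\{\gb_1\})\cup\{\gb_0\}$. Since $\gb_0\notin S$, the map
$P$ is an isometry of $W_S$ onto $W_{S^\circ}$, and it carries $N_S$ onto
$N_{S^\circ}$. By (\ref{merge}) it carries $(1-Y)N_S+[y]$ onto
$(1-Y^-)(N_{S^\circ}+W_L)$. Since $S$ is closed, $Y^-$ maps
$N_{S^\circ}+W_L$ into $W_{S^\circ}$. So $P$ identifies $X_S/[y]$ with the
space of a frame on $S^\circ$ which is extended by $(S^-,L,Y^-)$. Now apply
Proposition~\ref{isom}.

Finally consider the operator
$$\tilde P\circ(T\iota_{\gb_1}-U):G\to Q.$$
By (iii) it vanishes on $K$, so it factors through $C$. By (F1) it is
compact. It sends the unit vector $r_n$ to $\theta\tilde P(Ty_n)$. Thus
$\{\tilde P(Ty_n):n<\go\}$ is relatively compact in $Q$, and the lemma
follows from the preceding paragraph. \fin

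\section{The Space}

We now construct a space on which every operator preserves the submodule
generated by each test sequence, up to a compact error.

\begin{theorem}
\label{local}
There is an admissible set $S$ with the following property. For every
operator $T$ on $X_S$ and every test sequence $y$ in $W_S$, the set
$\{Ty_n:n<\go\}$ is relatively compact in $X_S/[y]$.
\end{theorem}

\proof Let $D$ be the set of pairs $(y,h)$, where $y$ is a test sequence
and $h$ is a linear map from some $K_n$ to $X_J$. It has cardinality at
most $\gl$. Take the functions $g_b$ of Lemma~\ref{bb}. For a trap $b$,
let $y^b$ be the first entry of $g_b$ at the root. For $t\in\Tr_b$, let
$h^b_t$ be the second entry of $g_b(t)$.

We build an increasing chain of admissible sets, starting with the set of
all coordinates which are not ends and taking unions at limits. Along the
way some branches are declared {\em spent}, and they remain so. The branch
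of every end in the current set will be spent.

We first explain how to {\em treat} a trap $b$. Suppose that the current
set is $S_0$, that $y^b$ lies in $W_{S_0}$, and that $b$ owns a branch
$\eta$ which is not spent. Put $\gb_0=(\eta,0)$ and
$\gb_1=(\eta,\xi(y^b))$. Both $S_0\cup\{\gb_0\}$ and $S_0\cup\{\gb_1\}$
are admissible. Consider the following condition.

\begin{trivlist}
\item[$(*)$] There are an admissible $S'\supseteq S_0\cup\{\gb_0\}$, with
$S'\setminus S_0$ countable, and an operator $U:G\to X_{S'}$ such that
$U\rest R=0$ and $U\rest K_n=h^b_{\eta\rest n}$ for all $n$.
\end{trivlist}

If $(*)$ fails, we add $\gb_0$ to the current set and declare $\eta$
spent. If $(*)$ holds, we fix witnesses $S'$ and $U$ and add $\gb_1$ to
the current set. In this case we declare spent the branches of all the
ends in $S'\setminus S_0$; these include $\eta$. In both cases one end is
added, its branch is owned by $b$, and countably many branches are spent.

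A trap has only $\cont$ branches, so it must be treated before they are
all spent. To arrange this we divide the construction into {\em rounds},
each consisting of $\cont$ steps. At the end of a round certain traps are
{\em retired}, and a retired trap is never treated afterwards. We maintain
that between rounds every spent branch has a retired owner.

Each round has its own {\em pool} of traps, to which countably many traps
are added at the start of each step. At step $0$ we add one trap which is
not retired. At step $\nu+1$ we add the owners of the branches spent at
step $\nu$. Each time we also add the countably many traps needed to keep
the pool closed under the following rule: if $b$ is in the pool and an end
$\gb$ is in the support of some $y^b_n$, then the owner of the branch of
$\gb$ is in the pool.

Fix a map from $\cont$ to $\cont\times\go$ which takes each value
cofinally often. Suppose it sends $\nu$ to $(\mu,k)$ with $\mu\leq\nu$.
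Then at step $\nu$ we {\em examine} the $k$th trap added at step $\mu$, if
there is one. In this way every member of the pool is examined at
cofinally many steps. We treat the examined trap $b$ if it is not retired,
it has not been treated before, and $y^b$ is supported in the current set.
This is possible: all the spent branches of $b$ were spent in the present
round, so there are at most $|\nu|\cdot\aleph_0<\cont$ of them.

At the end of the round we retire every trap in the pool. Then every spent
branch again has a retired owner. We continue with new rounds until all
the traps are retired. Let $S$ be the union of the chain.

\begin{claim}
\label{treated}
If $y^b$ lies in $W_S$, then $b$ has been treated.
\end{claim}

\proof (of the claim) Consider the first round in whose pool $b$ appears.
During this round $b$ is not retired. Let $\gb$ be an end in the support
of some $y^b_n$. It was added to the chain when the owner of its branch
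was treated. That owner is in the pool, so it is retired by the end of the
round. Hence $\gb$ was added in this round or an earlier one. There are
only countably many such $\gb$, and $\cont$ has uncountable cofinality. So
from some step of the round onwards, $y^b$ is supported in the current
set. The trap $b$ is examined after that step. This proves the claim.

\medskip

We now verify that $S$ has the required property. Let $T$ be an operator on
$X_S$ and let $y$ be a test sequence in $W_S$. Define $g:\Tr\to D$ by
$g(t)=(y,Tm_t)$, and choose $b$ with $g_b=g\rest\Tr_b$. Then $y^b=y$, so
$b$ was treated by Claim~\ref{treated}. We use the notation $S_0$, $\eta$,
$\gb_0$, $\gb_1$ of that treatment.

Suppose that $(*)$ failed. Then $\gb_0\in S$. The operator
$U=T\iota_{\gb_0}:G\to X_S$ vanishes on $R$, and its restriction to $K_n$
is $Tm_{\eta\rest n}=h^b_{\eta\rest n}$. Since $G$ is separable, the range
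of $U$ lies in $X_{S_1}$ for some countable closed $S_1\subseteq S$. But
then $S'=S_0\cup\{\gb_0\}\cup S_1$ and $U$ witness $(*)$. This is a
contradiction.

So $(*)$ held, $\gb_1\in S$, and witnesses $S'$ and $U$ were fixed. We check
the hypotheses of Lemma~\ref{step}. Clause (i) holds because $y$ lies in
$W_{S_0}$ and $\gb_1\notin S_0$. Clause (iii) holds because the union of
the $K_n$ is dense in $K$. For (ii), note that $S$ and $S'$ are simple and
both contain $S_0$. So two distinct ends of $S\cup S'$ with the same branch
must lie one in $S\setminus S_0$ and one in $S'\setminus S_0$. The branches
of the ends in $S'\setminus S_0$ were spent when $b$ was treated, so no end
added later has one of these branches. Thus the first of the two ends is
$\gb_1$, and the second is $\gb_0$. Lemma~\ref{step} now gives the
conclusion. \fin

\section{Calkin Algebras}

It remains to pass from test sequences to the whole space. The free
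coordinates will determine an element of $A$, and arbitrary bounded
sequences will then enter as small perturbations of free coordinates.
Theorem~\ref{main} is the case of the next theorem in which $A$ is the
scalar field.

\begin{theorem}
\label{global}
Let $\gl$, $V$ and $A$ be as in Section~2. There is a Schur space $X$ of
density $\gl$, containing $V$ isometrically, and a unital isomorphic
embedding of the algebra $A$ in $\Bd(X)$ such that
$$\Bd(X)=A\oplus\Kp(X).$$
In particular $\Bd(X)/\Kp(X)$ is isomorphic to $A$ as a Banach algebra.
\end{theorem}

\proof Let $S$ be given by Theorem~\ref{local} and put $X=X_S$. It is a
Schur space and an $A$-module. By Proposition~\ref{isom} it contains
$W_{\{*\}}$ and $W_\Lambda$ isometrically. So it contains $V$ and has
density $\gl$.

Let $a\in A$ and let $F$ be a compact operator. There are distinct
$i,j\in\Lambda$ with $\|F(e_i-e_j)\|$ as small as we please. Since
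$\|a(e_i-e_j)\|=2\|a\|$ and $\|e_i-e_j\|=2\|1\|$, we get
\begin{equation}
\label{ess}
\|a+F\|_{\Bd(X)}\geq\|a\|/\|1\|.
\end{equation}
So $A$ embeds isomorphically in $\Bd(X)$ and meets $\Kp(X)$ only in $0$.
Fix $T\in\Bd(X)$. We must find $a\in A$ such that $T-a$ is compact.

\begin{claim}
\label{diag}
Every infinite subset of $\Lambda$ contains a sequence $(i_n)$ of distinct
elements such that $Te_{i_n}-a_ne_{i_n}$ converges for some sequence
$(a_n)$ in $A$.
\end{claim}

\proof (of the claim) We may assume that the given set $L$ is countable.
The vectors $(e_i:i\in L)$ form a test sequence, so $(Te_i:i\in L)$ is
relatively compact modulo $W_L$. Hence there are an infinite
$L_0\subseteq L$, a vector $x\in X$ and a bounded family
$$v_i=\sum_{j\in L}a_{ij}e_j\in W_L\qquad(i\in L_0)$$
such that $Te_i-x-v_i\to0$ along $L_0$.

Let $\delta>0$. By (F2), every infinite subset of $L_0$ has an infinite
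subset $L'$ with $\sum_{j\in L'\setminus\{i\}}\|a_{ij}\|<\delta$ for all
$i\in L'$. Apply Theorem~\ref{local} to the test sequence $(e_i:i\in L')$.
It shows that $(v_i:i\in L')$ is relatively compact modulo $W_{L'}$. In
other words the vectors $\sum_{j\in L\setminus L'}a_{ij}e_j$, for
$i\in L'$, form a relatively compact set. So the vectors $v_i-a_{ii}e_i$,
for $i\in L'$, are within $\delta$ of a compact set.

Do this for $\delta=1,1/2,1/3,\ldots$ with decreasing sets $L'$, and take a
diagonal sequence. Along it the vectors $v_i-a_{ii}e_i$ form a relatively
compact set, so they converge along a subsequence. This proves the claim.

\begin{claim}
\label{const}
There is $a\in A$ such that every infinite subset of $\Lambda$ contains a
sequence $(i_n)$ of distinct elements for which $(T-a)e_{i_n}$ converges.
\end{claim}

\proof (of the claim) Suppose that the free coordinates
$i_0,j_0,i_1,j_1,\ldots$ are all distinct, and that both
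$Te_{i_n}-a_ne_{i_n}$ and $Te_{j_n}-b_ne_{j_n}$ converge. We show that
$a_n-b_n\to0$. The vectors $y_n=e_{i_n}-\vare e_{j_n}$ form a test
sequence. Up to a convergent sequence, $Ty_n$ equals
$$a_ne_{i_n}-\vare b_ne_{j_n}=a_ny_n+\vare(a_n-b_n)e_{j_n}.$$
So the vectors $(a_n-b_n)e_{j_n}$ are relatively compact in $X/[y]$. By
(\ref{quot}) and Proposition~\ref{isom}, the space $W_{\{j_n:n<\go\}}$
embeds isometrically in $X/[y]$. A relatively compact sequence with
disjoint supports in an $\ell_1$-sum tends to $0$. Thus $a_n-b_n\to0$.

Now let $(i_n)$ and $(a_n)$ be as in Claim~\ref{diag}. Applying what we have
just proved to pairs of disjoint subsequences shows that $(a_n)$ is Cauchy.
Applying it to disjoint subsequences of two such sequences shows that the
limit $a$ is always the same. This proves the claim.

\medskip

Put $T'=T-a$, and let $(x_n)$ be a bounded sequence in $X$. Choose a bounded
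sequence of representatives $w_n\in W_S$. Choose a countable closed
$S_1\subseteq S$ such that $w_n\in W_{S_1}$ and $T'x_n\in X_{S_1}$ for all
$n$. By Claim~\ref{const} there are distinct $i_n\in\Lambda\setminus S_1$
such that $T'e_{i_n}$ converges. For small enough $\delta>0$ the vectors
$y_n=e_{i_n}-\delta w_n$ form a test sequence.

By Theorem~\ref{local}, applied to $T'$, the sequence $(T'y_n)$ is
relatively compact in $X/[y]$. Hence so is $(T'x_n)$. No $i_n$ belongs to
$S_1$, so the frame in (\ref{quot}) extends
$(S_1,\emptyset,Y\rest N_{S_1})$. By Proposition~\ref{isom}, $X_{S_1}$
embeds isometrically in $X/[y]$. Therefore $(T'x_n)$ is relatively compact
in $X$, and $T'$ is compact. \fin

\begin{corollary}
Every finite dimensional unital algebra is isomorphic to the Calkin algebra
of a Schur space of density $\cont$. For every monoid $M$, the convolution
algebra $\ell_1(M)$ is isometrically isomorphic to the Calkin algebra of a
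Schur space.
\end{corollary}

\proof Only the isometry needs comment. For $A=\ell_1(M)$ multiplication is
contractive and $\|1\|=1$. So each $a$ acts on $X$ with norm at most
$\|a\|$, and (\ref{ess}) gives the reverse inequality modulo compact
operators. \fin

\begin{corollary}
If $\gl=\gl^{\aleph_0}$ is infinite, there are Schur spaces
$(X_\xi:\xi<\gl)$ of density $\gl$, each with very few operators, such that
every operator from $X_\xi$ to $X_\zeta$ is compact when $\xi\neq\zeta$.
\end{corollary}

\proof Let $A$ be the unitization of $\ell_1(\gl)$ with the pointwise
product, and let $p_\xi$ be its coordinate idempotents. Take $X$ from
Theorem~\ref{global} and put $X_\xi=p_\xi X$. This space contains the
vectors $p_\xi e_i$, so it has density $\gl$. If $T:X_\xi\to X_\zeta$ is an
operator, then $Tp_\xi=a+F$ with $a\in A$ and $F$ compact. So $T$ differs by
a compact operator from the restriction of $p_\zeta ap_\xi$. This element is
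$0$ if $\xi\neq\zeta$, and a scalar multiple of $p_\xi$ if $\xi=\zeta$. \fin

\noindent{\sc Remark}. The proof says nothing about densities $\gl$ with
$\gl^{\aleph_0}>\gl$. In particular it does not decide whether a space of
density $\aleph_1$ with very few operators exists when the continuum
hypothesis fails. We also do not know whether the spaces constructed here
have the approximation property.

\end{document}
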